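\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}[thma]{Lemma}
\newtheorem{prop}[thma]{Proposition}
\newtheorem*{thma*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[thma]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Hc}{H_{\mathrm{c}}}
\newcommand{\Hl}{H_{\mathrm{l}}}

\begin{document}

\title[The last path in the two-periodic Aztec diamond]{The last path at the rough-smooth interface in the two-periodic Aztec diamond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beffara, Chhita and Johansson proposed a family of level lines of the height function as a description of the rough-smooth interface in the two-periodic Aztec diamond. They conjectured that there is a last such path and that it converges to the Airy process. We prove this for every weight $a\in(0,1)$. More generally, the paths near the interface converge to the Airy line ensemble, uniformly on compact sets, and their backtracks are smaller than any positive power of the size of the diamond. The closed level lines are controlled through an Ising model on a doubled planar graph.
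\end{abstract}

\maketitle

\section{Introduction}

A large random tiling can split into frozen, rough and smooth regions. At a frozen-rough boundary there is an outermost lattice path, and for the uniform Aztec diamond it converges to the Airy process~\cite{Joh05}. At a rough-smooth boundary the tiling is random on both sides. The candidates for an interface are then undirected curves in a background of loops, and it is not clear that there is an outermost one.

The standard model for this question is the two-periodic Aztec diamond, which has a parameter $a\in(0,1)$. Its inverse Kasteleyn matrix was computed in~\cite{CY14} and analyzed in~\cite{CJ16}. Beffara, Chhita and Johansson showed in~\cite{BCJ18} that averaged height differences at the rough-smooth boundary converge to the extended Airy kernel point process. In~\cite{BCJ22} they introduced the \emph{squished paths}, and proved for $a<1/3$ that the signed numbers of these paths through intervals have the same limit. They conjectured that for every $a\in(0,1)$ there is a last squished path, and that it converges to the Airy process.

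Johansson and Mason~\cite{JM23} proved convergence of the last path when $a$ tends to zero polynomially fast with the size of the diamond. For all fixed $a$, Chhita, Dauvergne and Finn~\cite{CDF26} recently found the limit of the height function. They also proved that a different family of curves, the Temperleyan backbone paths, converges to the Airy line ensemble in finite-dimensional distributions. They leave the squished paths open, and point to the counting of loops and paths as the obstacle to reaching all $a$.

In this paper we prove the conjecture of~\cite{BCJ22} for all $a\in(0,1)$. We obtain the whole Airy line ensemble, and the convergence is uniform on compact sets. The rest of the introduction defines the model and the limit, and states the result informally.

\subsection{The two-periodic Aztec diamond}
Let $n=4m$, $e_1=(1,1)$ and $e_2=(-1,1)$. The Aztec diamond graph has white vertices at the points of $[0,2n]^2$ with (odd, even) coordinates and black vertices at the points with (even, odd) coordinates. Vertices differing by $\pm e_1$ or $\pm e_2$ are joined by an edge. Faces are labelled by their centers. A face $(z_1,z_2)$ with odd coordinates is an \emph{$a$-face} if $z_1+z_2\equiv2 \pmod 4$, and a \emph{$b$-face} otherwise. We call a face with even coordinates a \emph{cell}. Edges around $a$-faces have weight $a$, and edges around $b$-faces have weight $1$. A dimer covering is chosen with probability proportional to the product of its weights.

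\subsection{Squishing}
Squishing contracts every $b$-face to a point. The result is a piece of square lattice whose faces are the $a$-faces and whose edges are the cells. The edges carrying exactly one dimer of weight $a$ form closed \emph{loops}, and \emph{paths} with both ends on the boundary. These are the level lines of the height function on the $a$-faces; see Section~\ref{sec:comb}.

\subsection{The Airy line ensemble}
The Airy line ensemble~\cite{PS02,CH14} is a stationary sequence $\cA_1>\cA_2>\cdots$ of random continuous functions on $\mathbb R$. Its points at finitely many times form the determinantal process $\mu_{\mathrm{Ai}}$ with the extended Airy kernel. This kernel is
\[
\int_0^\infty e^{-s(\beta-\beta')}\mathrm{Ai}(\alpha+s)\mathrm{Ai}(\alpha'+s)\,ds\qquad\text{for }\beta\ge\beta',
\]
and minus the same integral over $(-\infty,0)$ for $\beta<\beta'$. The top line $\cA_1$ is the Airy process. Almost surely only finitely many lines meet a set $[-T,T]\times[-T,\infty)$; see~\cite{DV21}.

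\subsection{Informal statement of theorem}
Label the paths that start on the south side $\Gamma_0,\Gamma_1,\dots$ from west to east. Let $\Gamma_{i_0}$ be the last of them that ends on the west side.

\begin{thma*}[Informal version of Theorem~\ref{thm:main}]
Let $a\in(0,1)$. Rescale around the point where the main diagonal meets the rough-smooth boundary in the third quadrant. Then $\Gamma_{i_0},\Gamma_{i_0-1},\dots$ converge to $\cA_1,\cA_2,\dots$, uniformly on compact sets. With probability tending to one, no other path is seen there, and no path lies between $\Gamma_{i_0}$ and the center of the diamond.
\end{thma*}

\begin{remark}
Like the conjecture, the theorem concerns the point of the boundary that lies on the diagonal. We do not treat other points. The convergence is local: away from the diagonal, we say nothing about the paths at distances much larger than $m^{1/3}$ inside the rough region.
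\end{remark}

\begin{remark}
The relation between dimer level lines, the product of two Ising models and double random currents comes from~\cite{Dub11,BdT14,DCL19}. The operator norm bound in Appendix~\ref{app:KW} comes from~\cite{KLM13,Lis14}, and reflection positivity is classical~\cite{FILS78}. Our exact input on the Aztec diamond consists of the formulas of~\cite{CJ16} and the main theorem of~\cite{BCJ18}. The new steps are a bound on loops that holds conditionally on the paths, and a way to deduce the regularity of the paths from moments of height differences.
\end{remark}

\section{Combinatorial definitions}\label{sec:comb}

We use the coordinates $t=(z_1-z_2)/4$ and $u=(z_1+z_2)/4$, and measure distances in the maximum norm of $(t,u)$. The words horizontal and vertical refer to $t$ and $u$. The sides of the diamond are named by compass directions in the original coordinates. The main diagonal is $\{t=0\}$, and the center is $(t,u)=(0,2m)$.

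A \emph{site} is an $a$-face or $b$-face in $[-1,2n+1]^2$. Two sites are adjacent if they differ by $(\pm2,0)$ or $(0,\pm2)$ in the original coordinates. The outermost sites form the \emph{ring}. The squished graph $\mathbb G$ has the $b$-faces as \emph{vertices}, the cells as \emph{edges} and the $a$-faces as \emph{faces}; from now on these three words refer to $\mathbb G$. The faces lie at points $(t,u)\in\Z\times(\Z+\frac12)$. A \emph{column} is a line on which $t$ is a fixed integer.

The height function $h$ has $h(0,0)=1$. On crossing an edge of the dimer graph with its white end on the right, $h$ changes by $+3$ if that edge is a dimer and by $-1$ otherwise. Let $H$ be the restriction of $h/4$ to the sites. It is an integer on faces and a half-integer on vertices, and it differs by $\pm\frac12$ between adjacent sites. On the ring it equals $(z_1+1)/4$ on the south side and $(z_2+1)/4$ on the west side, and it is invariant under the half-turn about the center.

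The following is the usual six-vertex description of the Aztec diamond~\cite{EKLP92}.

\begin{lemma}\label{lem:6v}
The probability of $H$ is proportional to a product over the edges of $\mathbb G$. An edge contributes $a$ if its two faces have different heights, $1$ if its two endpoints have different heights, and $\sqrt{1+a^2}$ otherwise.
\end{lemma}

\begin{proof}
Each dimer borders exactly one cell. Each white or black vertex lies between two cells and between two adjacent sites. The height difference of these sites records which of the two cells contains its dimer. So $H$ determines whether a cell contains one dimer of weight $a$, one dimer of weight $1$, no dimer, or two parallel dimers. The total weights of these cases are $a$, $1$, $1$ and $1+a^2$. The numbers of cells and of dimers are fixed, so the number of cells with two dimers minus the number with none is constant. We may therefore replace the last two weights by their geometric mean.
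\end{proof}

In particular, the law of $H$ is invariant under the half-turn and under reflection in the main diagonal.

An edge is \emph{odd} if its two faces have different heights, say $j$ and $j+1$. Both of its endpoints then have height $j+\frac12$, which we call its \emph{level}. A vertex off the ring meets zero, two or four odd edges. In the last case we follow~\cite{BCJ22} and place a mirror joining the two low faces, so that the odd edges are paired around the two high faces. After rounding these corners, the odd edges form disjoint simple curves, the \emph{level lines}. The closed ones are \emph{loops} and the others are \emph{paths}.

Call a set of faces \emph{connected} if it is connected through shared edges, and \emph{$*$-connected} if it is connected through shared vertices. Consider a level line of level $j+\frac12$. The faces along its high side lie in one connected component of $\{H\ge j+1\}$. The faces along its low side lie in one $*$-connected component of $\{H\le j\}$. No level line of that level passes through either kind of component.

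For each $0\le i<2m$, each side of the diamond contains one endpoint of a path of level $i+\frac12$. Let $\Gamma_i$ and $\Gamma_i'$ be the paths of this level that start on the south and north sides. Paths do not cross, so there is a random index $i_0$ with the following property. For $i\le i_0$ the path $\Gamma_i$ ends on the west side and $\Gamma_i'$ ends on the east side, and for $i>i_0$ the reverse holds. We write $\Gamma$ for the collection of all paths.

The \emph{corridor height} $\Hc$ of a face is computed from the ring by counting only the height changes across paths. The \emph{loop height} is $\Hl=H-\Hc$. A face bordering a path lies inside no loop, so $\Hc=H$ there. Hence, for a path of level $j+\frac12$,
\begin{equation}\label{eq:sides}
\begin{split}
&\Hc\ge j+1\text{ on the component along its high side},\\
&\Hc\le j\text{ on the component along its low side}.
\end{split}
\end{equation}

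\section{Main Theorem}

Set $c=a/(1+a^2)$, $\xi=-\frac12\sqrt{1-2c}$, $u_c=2m(1+\xi)$ and
\[
c_0=\frac{(1-2c)^{2/3}}{(2c(1+c))^{1/3}},\qquad
\lambda_1=\frac{\sqrt{1-2c}}{2c_0},\qquad
\lambda_2=\frac{(1-2c)^{3/2}}{2cc_0^2}.
\]
The value of $c_0$ includes the correction of a misprint pointed out in~\cite{CDF26}. The rescaled coordinates of a point $z$ are
\[
\beta(z)=\frac{t(z)}{\lambda_2(2m)^{2/3}},\qquad
\alpha(z)=\frac{u(z)-u_c}{\lambda_1(2m)^{1/3}}+\beta(z)^2 .
\]
Let $f_m(\beta,\alpha)$ be a face nearest to the point with these coordinates. The window
\[
\cR_T=\{z:|\beta(z)|\le T,\ \alpha(z)\ge-T,\ u(z)\le 2m\}
\]
reaches from the rough-smooth boundary to the center. An event holds \emph{with high probability} (w.h.p.) if its probability tends to one as $m\to\infty$.

\begin{thma}\label{thm:main}
Let $a\in(0,1)$. The two-periodic Aztec diamonds and the Airy line ensemble can be coupled so that, for all $T\ge1$, $\eps>0$ and $k\ge1$, the following hold w.h.p.
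\begin{enumerate}
\item Every point $z\in\cR_T$ of a path lies on $\Gamma_{i_0+1-l}$ for some $l\ge1$, and satisfies $|\alpha(z)-\cA_l(\beta(z))|\le\eps$.
\item The path $\Gamma_{i_0+1-k}$ contains an arc from the line $\beta=-T-1$ to the line $\beta=T+1$ along which $|\alpha-\cA_k(\beta)|\le\eps$. This arc contains all points of the path in $\cR_T$ and all its points on the main diagonal.
\item Along this arc, $t$ never falls more than $m^{\eps}$ below its running maximum.
\end{enumerate}
\end{thma}

In particular, w.h.p.\ $\Gamma_{i_0}$ is the first path met on the way from the center to the southwest corner, and it converges to the Airy process. This is the conjecture stated after~\cite[Theorem 3.1]{BCJ22}. On the way we remove the hypothesis $a<1/3$ from that theorem. For $A=[\alpha^-,\alpha^+]$ put
\[
\kappa_m(\{\beta\}\times A)=\Hc(f_m(\beta,\alpha^+))-\Hc(f_m(\beta,\alpha^-)).
\]

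\begin{thma}\label{thm:kappa}
Let $a\in(0,1)$. For finitely many times $\beta_q$ and disjoint intervals $A_p=[\alpha_p^-,\alpha_p^+]$, the variables $\kappa_m(\{\beta_q\}\times A_p)$ converge jointly in law to the variables $\mu_{\mathrm{Ai}}(\{\beta_q\}\times A_p)$.
\end{thma}

The endpoints used in~\cite{BCJ22} differ from ours by $O(\log^2m)$. By Lemma~\ref{lem:avoid} this makes no difference.

\begin{remark}
The conjecture also predicts that $i_0$ is close to $m$. Our proof shows that $H(f_m(0,0))-i_0$ is tight. By~\cite[Theorem 1]{CDF26} and the convergence in law of the height of the smooth region~\cite{BN25,CDF26}, so is $H(f_m(0,0))-m$. Hence $i_0-m$ is tight. We do not use this below.
\end{remark}

Section~\ref{sec:aux} states the ingredients of the proof, and Section~\ref{sec:proof} deduces the two theorems from them. Section~\ref{sec:loops} proves the statements about loops and the diagonal. Section~\ref{sec:moments} estimates moments of height differences. Section~\ref{sec:geometry} uses these moments to prove the regularity of the paths.

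\section{Auxiliary Results}\label{sec:aux}

Define the strip $\cW$ and the weight $w$ by
\[
\cW=\{|t|\le Tm^{2/3},\ u_c-Tm^{1/3}\le u\le2m+Tm^{1/3}\},\qquad
w(z)=e^{-m^{-1/3}(u(z)-u_c)_+}.
\]
Every statement about $\cW$ holds for each fixed $T$, so we enlarge $T$ in proofs without comment. The constants $C$ (large) and $c_*$ (small) may change from line to line. They depend on $a$ and on the fixed parameters of the statement at hand. We omit integer parts when they play no role.

\subsection{Control of loops}
Define $J>0$ by $\sinh2J=a$, and put $\zeta=(1+\sqrt2)\tanh J$. The condition $a<1$ is equivalent to $\zeta<1$.

\begin{prop}\label{prop:loops}
The following bounds hold uniformly in $m$ and $\Gamma$.
\begin{enumerate}
\item If $x_1,y_1,\dots,x_k,y_k$ are vertices at mutual distances at least $\rho\ge1$, then
\[
\Pp[\,x_i\text{ and }y_i\text{ lie on a common loop for every }i\mid\Gamma\,]\le(Ck\zeta^{\rho})^k,
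\]
where $C$ depends only on $a$.
\item Let $\phi$ be a real function on the faces, supported at distance at least $d$ from the paths and the ring. Then for every integer $p\ge1$,
\[
\E\Big[\Big(\sum_f\phi(f)\Hl(f)\Big)^{2p}\,\Big|\,\Gamma\Big]^{1/2p}\le C\big(\|\phi\|_2+e^{-c_*d}\|\phi\|_1\big).
\]
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:diagonal}
W.h.p., every arc of a path between two consecutive crossings of the main diagonal has diameter at most $\log^2m$.
\end{prop}

Both propositions are proved in Section~\ref{sec:loops}.

\subsection{Averaged height differences}
Let $M=\lfloor\log m\rfloor$. For $\beta_q$ and $A_p$ as in Theorem~\ref{thm:kappa} and $1\le k\le M$, define the faces
\[
\begin{split}
f^\pm_{p,q,k}={}&\Big(4\lfloor m(1+\xi)\rfloor+2\lfloor\alpha_p^\pm\lambda_1(2m)^{1/3}\pm\lambda_1\log^2m\rfloor\pm1-2\lfloor\beta_q^2\lambda_1(2m)^{1/3}\rfloor\Big)e_1\\
&-2\lfloor\beta_q\lambda_2(2m)^{2/3}+k\lambda_2\log^2m\rfloor e_2 .
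\end{split}
\]
They lie within distance $O(\log^3m)$ of $f_m(\beta_q,\alpha_p^\pm)$. The next result is~\cite[Theorem 1.1]{BCJ18}, in the form given in~\cite[Theorem 4.3]{BCJ22}.

\begin{thma}[\cite{BCJ18}]\label{thm:BCJ}
For all $a\in(0,1)$, the variables
\[
\frac1M\sum_{k=1}^M\big(H(f^+_{p,q,k})-H(f^-_{p,q,k})\big)
\]
converge jointly in law to the variables $\mu_{\mathrm{Ai}}(\{\beta_q\}\times A_p)$.
\end{thma}

\subsection{Regularity of paths}
The next three propositions are proved in Section~\ref{sec:geometry}. The first says that a path is locally almost horizontal and separates two different corridor heights.

\begin{prop}\label{prop:isolate}
Fix $0<\theta\le1/8$. W.h.p., for every point $z\in\cW$ of a path there is $\rho\in[100m^\theta,Cm^\theta]$ with the following properties.
\begin{enumerate}
\item No path meets the two \emph{bands} $z+[-2\rho^{1.1},2\rho^{1.1}]\times\pm[\rho,10\rho]$.
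\item The corridor heights of the two bands lie on opposite sides of the level of the path.
\item The maximal arc of the path through $z$ inside $z+[-\rho^{1.1},\rho^{1.1}]\times[-5\rho,5\rho]$ joins the two vertical sides of this rectangle.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:hit}
Fix $B\ge1$. There is an event $\mathcal G$ of high probability with the following property. Let $1\le k\le5$, and let $I_1,\dots,I_k\subset\cW$ be segments of columns, of length at most $L$, where $m^{1/10}\le L\le m^{1/3}$. Suppose that any two points on different segments satisfy
\[
B^{-1}m^{1/3}(1+|\Delta t|)\le|\Delta u|^3\le Bm .
\]
Then, with $\bar w$ the maximum of $w$ on the segments,
\[
\Pp[\mathcal G,\ \text{every $I_i$ is crossed by a path}]\le C\bar w\,(Lm^{-1/3})^k+Cm^{-10}.
\]
\end{prop}

The \emph{width} and \emph{height} of an arc are the oscillations of $t$ and of $u$ along it.

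\begin{prop}\label{prop:modulus}
Fix $0<\delta\le10^{-5}$. The probability that some arc of a path, contained in $\cW$, has width at most $\delta m^{2/3}$ and height at least $10\delta^{1/3}m^{1/3}$ is at most $C\delta^{1/3}+o(1)$. The constant $C$ does not depend on $\delta$.
\end{prop}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:kappa}}\label{sec:proof}

We begin with a lemma.

\begin{lemma}\label{lem:avoid}
\begin{enumerate}
\item For deterministic points $z_m\in\cW$, w.h.p.\ no path comes within distance $m^{1/4}$ of $z_m$.
\item We have
\[
\lim_{R\to\infty}\limsup_{m\to\infty}\Pp\big[\text{a path meets }\cW\cap\{u\ge u_c+Rm^{1/3}\}\big]=0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:modulus} in a larger strip, and discard an event of probability $C\delta^{1/3}+o(1)$. A path followed from a point of $\cW$ then moves vertically by at most $10\delta^{1/3}m^{1/3}$ before it has covered width $\delta m^{2/3}$.

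A path passing near $z_m$ therefore crosses one of the two columns at distance $\delta m^{2/3}/3$ from $z_m$, within a deterministic segment of length $30\delta^{1/3}m^{1/3}$. By Proposition~\ref{prop:hit}, this has probability at most $C\delta^{1/3}+o(1)$.

A path as in (2) crosses one of $C/\delta$ deterministic columns at a point with $u\ge u_c+(R-1)m^{1/3}$. Cover these columns by segments of length $m^{1/3}$. Proposition~\ref{prop:hit} bounds the probability by $Ce^{-R}/\delta+o(1)$. Let $R\to\infty$, and in both cases let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
By Lemma~\ref{lem:avoid}(1), w.h.p.\ the faces $f^\pm_{p,q,k}$ have the same corridor height as $f_m(\beta_q,\alpha_p^\pm)$ and are at distance at least $m^{1/4}/2$ from the paths. Proposition~\ref{prop:loops}(2), with $\|\phi\|_2=M^{-1/2}$, shows that the average of their loop heights tends to zero in probability. Now apply Theorem~\ref{thm:BCJ}.
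\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $j$ be the corridor height of the face $(t,u)=(0,2m-\frac12)$, which is next to the center. Say that a path has \emph{rank} $l$ if its level is $j-l+\frac12$. Put
\[
N_m(\beta,\alpha)=j-\Hc(f_m(\beta,\alpha)),\qquad N(\beta,\alpha)=\#\{l:\cA_l(\beta)>\alpha\}.
\]

\emph{Step 1: the coupling.}
Given $\alpha_1<\dots<\alpha_r$, apply Theorem~\ref{thm:kappa} at finitely many times to the intervals $[\alpha_1,\alpha_2-\delta],\dots,[\alpha_r,R]$. By Proposition~\ref{prop:hit}, a path crosses one of the gaps with probability $O(\delta)+o(1)$. By Lemma~\ref{lem:avoid}(2), $N_m(\beta,R)=0$ with probability close to one when $R$ is large. Hence $N_m\to N$ in finite-dimensional distributions. By Skorokhod's theorem there is a coupling in which, for all rational $\beta$ and $\alpha$, w.h.p.\ $N_m(\beta,\alpha)=N(\beta,\alpha)$. We use this coupling from now on.

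\emph{Step 2: a fixed time.}
Fix a rational $\beta$, and $R,\eps>0$. We claim that w.h.p.\ the following holds. Whenever a path crosses the column of $f_m(\beta,0)$ at a point $z$ with $\alpha(z)\ge-R$ and $u(z)\le2m$, its rank $l$ satisfies
\begin{equation}\label{eq:near}
l\ge1\quad\text{and}\quad|\alpha(z)-\cA_l(\beta(z))|\le\eps .
\end{equation}

By Lemma~\ref{lem:avoid}(2) we may increase $R$ and consider only $|\alpha(z)|\le R$. Take a rational grid of mesh $\delta<\eps/2$ covering $[-R-1,R+1]$, and call the corresponding faces $f_m(\beta,\alpha)$ grid faces. W.h.p.\ $N_m=N$ at the grid faces, and no path comes within $m^{1/4}$ of them.

Cover this part of the column by segments of length $m^{1/9}/4$, and apply Proposition~\ref{prop:hit} with $k=2$. Outside an event of probability $C\delta+o(1)$, any two crossings between consecutive grid faces are within distance $m^{1/9}$ of each other.

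Let $\alpha^-<\alpha^+$ be the grid values on either side of $z$, and apply Proposition~\ref{prop:isolate} with $\theta=1/8$. The two bands meet the column between these two grid faces, one above and one below the whole group of crossings. So their corridor heights are $j-N(\beta,\alpha^\pm)$. These lie on opposite sides of $j-l+\frac12$, and $N$ is nonincreasing in $\alpha$. Therefore
\[
N(\beta,\alpha^+)<l\le N(\beta,\alpha^-).
\]
This gives $l\ge1$ and $\alpha^-<\cA_l(\beta)\le\alpha^+$. Letting $\delta\to0$ proves the claim.

\emph{Step 3: all times.}
We show that w.h.p.\ \eqref{eq:near} holds at every point of a path in $\cR_R$. Apply Step 2, with $R+1$ and $\eps/2$, at finitely many rational times. Choose these so that a path starting in $\cR_R$ meets one of their columns before it has covered width $\delta m^{2/3}$. By Proposition~\ref{prop:modulus}, outside an event of probability $C\delta^{1/3}+o(1)$, both $\alpha$ and $\beta$ change by at most $C\delta^{1/3}$ on the way. By Lemma~\ref{lem:avoid}(2), the path stays in $\{u\le2m\}$. Only finitely many Airy lines are involved, and they are uniformly continuous on compact sets. Letting $\delta\to0$ gives the assertion.

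\emph{Step 4: one arc of each rank.}
Fix $l\ge1$ and assume $\eps<1$. Choose an integer $R\ge T+1$ such that, with probability close to one, $\cA_l>-R+1$ on $[-T-1,T+1]$. We work on this event.

Apply Proposition~\ref{prop:isolate}(3) with $1.1\theta<\min(\eps,1/8)$. It implies the following \emph{no-turning property}. If $t$ attains its maximum over an arc of a path in $\cW$ at a point $z$, then one end of the arc has $t\ge t(z)-Cm^{1.1\theta}$. Indeed, otherwise the arc contains the maximal arc through $z$ in the rectangle, which extends to the right of $z$. The analogous statement holds for minima.

Take a point of $\cR_R$ with $|\beta|\le T$ on a path of rank $l$. Follow the path in both directions until $|\beta|=T+1$. By Step 3 the resulting arc stays within $\eps$ of $\cA_l$, so it cannot leave $\cR_R$ before then. By the no-turning property its two ends are on opposite sides, and it satisfies (3). We call it a \emph{crossing arc}.

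By Proposition~\ref{prop:diagonal}, a path containing a crossing arc meets the diagonal only along that arc. Different crossing arcs of rank $l$ therefore lie on different paths, so there are at most two of them. Along the diagonal from $f_m(0,-R)$ to the center, $\Hc$ goes from $j-N(0,-R)\le j-l$ to $j$. Paths of rank $l$ thus cross this segment an odd number of times, and so does each crossing arc. Hence there is exactly one crossing arc of rank $l$, and $f_m(0,-R)$ is on the low side of its path.

This path has one end in $\{t>0\}$ and the other in $\{t<0\}$. So it joins south to west, or north to east. It does not meet the diagonal below $f_m(0,-R)$, so the southwest corner is on its low side. This excludes the second case. Therefore the path is $\Gamma_{j-l}$, and $j-l\le i_0$.

\emph{Step 5: the index.}
By Steps 3 and 4, w.h.p.\ the first path met along the diagonal from the center towards the southwest is $\Gamma_{j-1}$, and $i_0\ge j-1$. W.h.p.\ no path comes near the center. So by the half-turn symmetry, the first path met towards the northeast is $\Gamma'_{j-1}$. If $i_0\ge j$, then $\Gamma_j$ joins south to west and separates $\Gamma_{j-1}$ from $\Gamma'_{j-1}$. It would then meet the diagonal segment between them, which is impossible. Hence $j=i_0+1$ w.h.p.

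Statements (2) and (3) now follow from Step 4 with $l=k$. Statement (1) follows from Steps 3 and 4, because the number of ranks that can occur in $\cR_T$ is tight.
\end{proof}

\section{Proofs of Proposition~\ref{prop:loops} and Proposition~\ref{prop:diagonal}}\label{sec:loops}

We need the following lemma, which is proved in Appendix~\ref{app:KW}.

\begin{lemma}\label{lem:KW}
Consider the Ising model with coupling $J$ and no field on a finite planar multigraph of maximum degree at most four. For distinct vertices $x,y$ at graph distance $d$,
\[
\langle\tau_x\tau_y\rangle\le\frac{16\,\zeta^d}{1-\zeta}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:loops}]
We condition on $\Gamma$ throughout.

\emph{The conditional law.}
Delete the edges of the paths from $\mathbb G$. A vertex on a path retains at most two edges. If the path turns there around a high face, the remaining edges are either both odd or both not odd, and we leave the vertex as it is. In every other case the mirror rule or the ring forbids the remaining edges to be odd, and we split the vertex into leaves. Call the resulting plane graph $G$.

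A vertex of $G$ is \emph{pinned} if it comes from a vertex on a path or on the ring. Pinned vertices have degree at most two, and their heights are determined by $\Gamma$. They all lie on the outer face of $G$, since they can be reached from outside along the paths.

Put $\sigma_x=(-1)^{H(x)-1/2}$ for a vertex $x$. Let $E_\sigma$ be the set of edges of $G$ whose endpoints have equal spins, and let $\eta$ be the set of odd edges of $G$. For a vertex $x$ and an adjacent face $f$,
\begin{equation}\label{eq:increment}
H(x)-H(f)=\tfrac12\sigma_x(-1)^{H(f)}.
\end{equation}
Moreover $(-1)^{H(f)}$ changes sign exactly across odd edges. So $(\sigma,\eta)$ determines $H$.

The pairs that occur are exactly those in which $\sigma$ has the prescribed pinned values and $\eta\subset E_\sigma$ has even degree at every vertex of $G$. Indeed, for such a pair the increments~\eqref{eq:increment} sum to zero around every cell, so they define a height function with the right values on the ring. No cycle of $G$ surrounds a face bordering a path. These faces therefore keep their heights, and the mirror rule returns the paths $\Gamma$. Since $\sqrt{1+a^2}=\cosh2J$, Lemma~\ref{lem:6v} gives $(\sigma,\eta)$ the weight
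\begin{equation}\label{eq:weight}
(\sinh2J)^{|\eta|}(\cosh2J)^{|E_\sigma\setminus\eta|}.
\end{equation}

Form $\hat\eta\supset\eta$ by adding each edge of $E_\sigma\setminus\eta$ independently with probability $1-1/\cosh2J$. We call the components of $\hat\eta$ \emph{clusters}. The triple $(\sigma,\eta,\hat\eta)$ has weight
\[
(\sinh2J)^{|\eta|}(\cosh2J-1)^{|\hat\eta\setminus\eta|},
\]
subject to $\sigma$ being constant on clusters. Given $(\eta,\hat\eta)$, the spins of the clusters without pinned vertices are thus independent fair signs.

\emph{Clusters are small.}
Let $A$ be a set of $2k$ vertices of $G$. Let $\mathcal F_A$ be the increasing event that every cluster contains an even number of them. Given $\sigma$, the set $\eta$ is an even subgraph of $E_\sigma$ with weight $(\tanh2J)^{|\eta|}$. Adding edges of $E_\sigma$ to it independently with probability $\tanh2J$ produces the random-cluster representation of the Ising model on $E_\sigma$ with coupling $2J$~\cite{GJ09}. In that representation the probability of $\mathcal F_A$ is the correlation of $\tau_A=\prod_{x\in A}\tau_x$. Since $1-1/\cosh2J\le\tanh2J$, we obtain
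\begin{equation}\label{eq:FK}
\Pp[\mathcal F_A\mid\sigma]\le\langle\tau_A\rangle_{E_\sigma,2J}.
\end{equation}

Now give two spin configurations $\tau,\tau'$ on $G$ the weight
\[
\exp\Big(J\sum_{xy\in E(G)}(\tau_x\tau_y+\tau'_x\tau'_y)\Big),
\]
subject to $\tau_x\tau_x'$ taking the prescribed value at each pinned vertex. In terms of $\sigma=\tau\tau'$, this weight is $\exp(2J\sum_{xy\in E_\sigma}\tau_x\tau_y)$. Its sum over $\tau$ is, up to a constant factor, the sum of~\eqref{eq:weight} over $\eta$. So $\sigma$ has the right law, and the average of the right side of~\eqref{eq:FK} is the expectation of $\tau_A$ in this model.

This model is an Ising model with couplings $\pm J$ on the graph $\tilde G$ obtained by gluing two copies of $G$ at the pinned vertices. By Ginibre's inequality~\cite{Gin70}, changing all couplings to $+J$ can only increase $\langle\tau_A\rangle$. The graph $\tilde G$ is planar, because the pinned vertices lie on one face of $G$. It has maximum degree at most four, because the pinned vertices have degree at most two in $G$. Graph distances in $\tilde G$ are at least the distances between the corresponding points of $\mathbb G$.

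Newman's Gaussian inequality~\cite{New75} bounds $\langle\tau_A\rangle$ by the sum, over pairings of $A$, of products of two-point functions. Lemma~\ref{lem:KW} now gives
\begin{equation}\label{eq:cluster}
\Pp[\mathcal F_A]\le(2k)^k(C\zeta^\rho)^k
\end{equation}
when the points of $A$ are at mutual distances at least $\rho$. The vertices of a loop are never split and lie in one cluster, so this proves (1).

\emph{The loop height.}
Write $\Hl=\sum_QH_Q$, where $H_Q$ is the contribution of the loops in the cluster $Q$. By~\eqref{eq:increment}, $H_Q$ is the spin of $Q$ times a function of $(\eta,\hat\eta)$. It vanishes outside the bounding rectangle of $Q$, and $|H_Q|\le\operatorname{diam}Q$.

If $H_Q(f)H_Q(f')\ne0$, then $Q$ contains vertices $x,y$ with
\[
|x-y|=\operatorname{diam}Q\ge\max(|f-f'|,|x-f|).
\]
There are $O(r^3)$ pairs $x,y$ with $|x-y|=r\ge|x-f|$. Minkowski's inequality and~\eqref{eq:cluster} with $k=1$ give
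\[
\Big\|\sum_Q|H_Q(f)H_Q(f')|\Big\|_{L^p}\le C\sum_{r\ge|f-f'|}r^5\zeta^{r/p}\le Ce^{-c_*|f-f'|}.
\]
By Khintchine's inequality, the clusters without pinned vertices contribute at most
\[
C\Big(\sum_{f,f'}|\phi(f)\phi(f')|e^{-c_*|f-f'|}\Big)^{1/2}\le C\|\phi\|_2
\]
to the $L^{2p}$ norm of $\sum\phi\Hl$. A cluster that contains a pinned vertex and contributes at a face in the support of $\phi$ has diameter at least $d$. The same counting shows that these clusters contribute at most $Ce^{-c_*d}\|\phi\|_1$. This proves (2).
\end{proof}

\begin{remark}
With our definition a path may touch itself at a mirror. One may prefer to count the closed excursion between the two visits as a loop. This changes none of the results, because w.h.p.\ all such excursions have diameter at most $\log^2m$. To see this, note that the low faces along an excursion are enclosed by a $*$-connected circuit of high faces. So the excursion shares no edge with the paths defined by the opposite mirror rule, and it lies in one cluster for that rule. The proof of~\eqref{eq:cluster} applies equally to the opposite rule.
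\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:diagonal}]
Fix the heights of the faces on the diagonal. The two halves of the diamond then interact only through the edges that cross the diagonal. By Lemma~\ref{lem:6v}, the weight of such an edge, as a matrix indexed by the heights of its two endpoints, is
\[
(a)\qquad\text{or}\qquad\begin{pmatrix}\sqrt{1+a^2}&1\\1&\sqrt{1+a^2}\end{pmatrix}.
\]
Both matrices are positive definite, so the measure is reflection positive. By the Cauchy--Schwarz inequality, $\Pp[E]^2\le\Pp[E\cap\bar E]$ for every event $E$ that depends only on the heights in $\{t\ge0\}$, where $\bar E$ is its mirror image.

Fix two edges $e,e'$ that cross the diagonal. Let $E$ be the event that a level line runs from $e$ to $e'$ inside $\{t>0\}$, along an arc of diameter greater than $\log^2m$. On $E\cap\bar E$ the two arcs form a loop. By Proposition~\ref{prop:loops}(1),
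\[
\Pp[E]^2\le Cm^4\zeta^{\log^2m}.
\]
Now sum over the $O(m^2)$ pairs $e,e'$ and over the two halves.
\end{proof}

\section{Moments of height differences}\label{sec:moments}

Let $K$ be the Kasteleyn matrix, with entries equal to the edge weight in the directions $\pm e_1$ and to $\mathrm i$ times the edge weight in the directions $\pm e_2$. The dimers form a determinantal process~\cite{Ken97}. Its kernel at two dimer edges $\mathsf e=(\mathsf b,\mathsf w)$ and $\mathsf e'=(\mathsf b',\mathsf w')$ is
\[
\mathcal L(\mathsf e,\mathsf e')=K(\mathsf b,\mathsf w)K^{-1}(\mathsf w',\mathsf b).
\]
As in~\cite{CJ16}, write $K^{-1}=\mathbb K^{-1}-\mathbb K_{\mathrm A}$. Here $\mathbb K^{-1}$ is the bounded inverse of the full-plane Kasteleyn matrix, and it defines the smooth phase in the same way. Put
\[
\cC=\frac{1-\sqrt{1-2c}}{\sqrt{2c}}<1,\qquad
g(t,u)=(1+|t|)^{-1/2}\exp\Big(-\frac{c_1u^2}{1+|t|+|u|}\Big),
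\]
where $c_1>0$ is a small constant depending only on $a$. The next lemma is proved in Appendix~\ref{app:kernel}.

\begin{lemma}\label{lem:kernel}
For all white $x$ and black $y$,
\[
|\mathbb K^{-1}(x,y)|\le C\,\cC^{2|t(x)-t(y)|}g(x-y).
\]
If $x,y\in\cW$ and $|u(x)-u(y)|\le2m^{1/2}$, then
\[
|\mathbb K_{\mathrm A}(x,y)|\le Cm^{-1/3}\,\cC^{2t(y)-2t(x)}w(x).
\]
\end{lemma}

A \emph{steep chain} is a sequence of faces, consecutive ones sharing an edge, that never steps down and never takes two horizontal steps in a row. A \emph{probe of length $L$} is a random variable
\[
X=\sum_f\phi(f)H(f),\qquad\sum_f\phi(f)=0,\qquad\|\phi\|_1\le2,
\]
where $\phi$ is deterministic and is supported on a given steep chain of at most $L$ faces.

\begin{lemma}\label{lem:smooth}
In the full-plane smooth phase, every probe satisfies $\|X\|_{L^{2p}}\le C\|\phi\|_2$, where $C$ depends only on $a$ and $p$.
\end{lemma}

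\begin{proof}
Consider the dimer model on the union of the $b$-faces in a large rectangle. Split its Kasteleyn matrix as $K_b+K_a$ according to the edge weights. On each $a$-face or $b$-face, the full-plane matrix has a block equal to the weight times $\left(\begin{smallmatrix}1&\mathrm i\\ \mathrm i&1\end{smallmatrix}\right)$. Hence $K_b/\sqrt2$ is unitary and $\|K_a\|\le\sqrt2\,a$. The Neumann series shows that the inverse converges entrywise to $\mathbb K^{-1}$ as the rectangle grows.

The proofs of Lemma~\ref{lem:6v} and Proposition~\ref{prop:loops} apply unchanged to this model. The surrounding $a$-faces have constant height, the surrounding $b$-faces are pinned leaves, and there are no paths. Now let the rectangle grow in Proposition~\ref{prop:loops}(2).
\end{proof}

Fix $\theta,B>0$. Two probes are \emph{separated} if the displacement between any point of the first chain and any point of the second satisfies
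\[
m^\theta\le|\Delta u|\le m^{1/2},\qquad g(\Delta t,\Delta u)\le Bm^{-1/3}.
\]

\begin{prop}\label{prop:moments}
Fix integers $k,p\ge1$. Let $X_1,\dots,X_k$ be pairwise separated probes in $\cW$, of length $L\le m^{1/3}$. Let $\bar w$ be the maximum of $w$ on their chains. Then
\[
\E\Big[\prod_{i=1}^kX_i^{2p}\Big]\le C\Big(\bar w\,(Lm^{-1/3})^k+\max_i\|\phi_i\|_2^{2p}+m^{-p}\Big).
\]
\end{prop}

\begin{proof}
The height difference of two neighboring faces is the difference of the indicators of the two dimers of weight $a$ between them. Summation by parts gives $X_i=\sum_{\mathsf e}\psi_i(\mathsf e)\mathbf 1_{\mathsf e}$. Here $|\psi_i|\le1$, and $\psi_i$ is supported on at most $2L$ dimer edges along the $i$th chain.

A joint cumulant of such sums is a linear combination, with universal coefficients, of cyclic sums
\begin{equation}\label{eq:cycle}
\sum_{\mathsf e_1,\dots,\mathsf e_s}\ \prod_{r=1}^s\Psi_r(\mathsf e_r)\mathcal L(\mathsf e_r,\mathsf e_{r+1}),\qquad\mathsf e_{s+1}=\mathsf e_1 .
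\end{equation}
Each $\Psi_r$ is a nonempty product of functions $\psi_i$, and each argument of the cumulant is used exactly once. Let $S$ be the set of probes occurring in the cumulant. Since the supports are disjoint, every nonzero term visits the chain of each probe in $S$. Insert $K^{-1}=\mathbb K^{-1}-\mathbb K_{\mathrm A}$. This writes the cumulant as $\mathrm{cum}^{\mathrm{sm}}+\mathrm{cum}^{\mathrm A}$. The first part is the cumulant in the smooth phase. The second collects the terms with at least one factor $\mathbb K_{\mathrm A}$.

The sum~\eqref{eq:cycle} does not change when $\mathcal L(\mathsf e,\mathsf e')$ is multiplied by $\cC^{2t(\mathsf e')-2t(\mathsf e)}$. After this conjugation, Lemma~\ref{lem:kernel} bounds each smooth factor by $Cg$ and each factor $\mathbb K_{\mathrm A}$ by $C\bar wm^{-1/3}$. Cut the cycle at every factor $\mathbb K_{\mathrm A}$ and at every factor joining two different chains. Each cut factor is at most $Cm^{-1/3}$.

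Each remaining piece lies along one steep chain. The sum of $g(\mathsf e-\mathsf e')$ over $\mathsf e'$ along the chain is bounded, so summing over the piece gives at most $CL$. There are as many pieces as cuts, and at least one piece for each probe in $S$. Since $Lm^{-1/3}\le1$, we get
\[
|\mathrm{cum}^{\mathrm A}|\le C\bar w\,(Lm^{-1/3})^{|S|}.
\]
If $|S|\ge2$, the exponential decay of $\mathbb K^{-1}$ gives $|\mathrm{cum}^{\mathrm{sm}}|\le Ce^{-c_*m^\theta}$. If $S=\{i\}$ and the cumulant has order $r$, Lemma~\ref{lem:smooth} gives $|\mathrm{cum}^{\mathrm{sm}}|\le C\|\phi_i\|_2^r$.

Expand the moment in cumulants, and split each cumulant in this way. All factors are bounded. A product containing a smooth cumulant with $|S|\ge2$ is $O(m^{-p})$. In any other product there are two cases. If every probe occurs in some factor $\mathrm{cum}^{\mathrm A}$, the product is at most $C\bar w(Lm^{-1/3})^k$. Otherwise, for some $i$, all $2p$ copies of $X_i$ lie in smooth cumulants of $X_i$ alone, and the product is at most $C\|\phi_i\|_2^{2p}$.
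\end{proof}

We record two consequences. First, suppose that also $\|\phi_i\|_2\le m^{-\theta'}$ for all $i$ and some fixed $\theta'>0$. Markov's inequality with a large $p$ gives
\begin{equation}\label{eq:fire}
\Pp\big[|X_i|\ge\tfrac12\text{ for all }i\big]\le C\bar w\,(Lm^{-1/3})^k+Cm^{-100}.
\end{equation}
Second, two faces of $\cW$ at distance at most $m^{1/4}$ can both be joined to a third face by steep chains of length $O(m^{1/4})$. So all moments of their height difference are bounded. For every $\epsilon>0$, a union bound then shows that w.h.p.
\begin{equation}\label{eq:osc}
|H(x)-H(y)|\le m^\epsilon\quad\text{for all sites $x,y\in\cW$ with }|x-y|\le m^{1/4}.
\end{equation}

\section{Geometry of the paths}\label{sec:geometry}

To apply~\eqref{eq:fire}, we must show that every path is detected by some probe. The danger is a thin finger, across which the height changes cancel. The first lemma excludes such fingers, because cutting one off would create a long loop.

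\subsection{Cutting paths into loops}
For a rectangle $B$ of faces, let $\partial B$ be the set of its outermost faces.

\begin{lemma}\label{lem:cut}
Fix $0<\epsilon<1/10$ and put $D=m^\epsilon$. W.h.p.\ the following holds for every rectangle $B\subset\cW$ of diameter at most $m^{1/5}$ and all integers $j$ and $\rho\ge\log^2m$.

Let $U$ be a union of connected components of $B\cap\{H\ge j+1\}$, or a union of $*$-connected components of $B\cap\{H\le j\}$. Let $A$ be a set of edges of paths of level $j+\frac12$, each bordering a face of $U$. Suppose that these edges are at mutual distances at least $3\rho$ and at distance at least $2\rho$ from $\partial B$. Then
\[
\rho\,|A|\le D^3\,|U\cap\partial B|.
\]
\end{lemma}

\begin{proof}
Assume $A\ne\emptyset$, and first take $U\subset\{H\ge j+1\}$. The set $S=U\cap\partial B$ is nonempty, since the faces along a path lead to the ring. For each edge of $A$, choose an endpoint $x$ and follow the path to the first vertex $y$ at distance $\rho$ from $x$. The resulting $2|A|$ vertices are at mutual distances at least $\rho/2$.

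Fix $B$, $j$, $\rho$, $S$, $A$ and these vertices. Consider the height functions that satisfy~\eqref{eq:osc} and give rise to these data. Let $\operatorname{dist}$ be the graph distance between sites, and put
\[
\chi=j+\tfrac12\operatorname{dist}(\cdot,S).
\]
Define $H'=\min(H,\chi)$ at the sites with $\operatorname{dist}(\cdot,S)\le2D+4$, and $H'=H$ elsewhere. At these sites $H\le j+1+D$, so $H'=H$ wherever $\operatorname{dist}(\cdot,S)\ge2D+2$. Hence $H'$ is a height function.

The two functions differ on a fixed set of $O(|S|D^2)$ sites. So the map $H\mapsto H'$ changes weights by a factor of at most $e^{C|S|D^2}$, and each $H'$ has at most $e^{C|S|D^2}$ preimages.

On faces we have
\[
\{H'\ge j+1\}=\{H\ge j+1\}\setminus S .
\]
The arcs from $x$ to $y$ are therefore still arcs of level lines of $H'$. The faces on their high side lie in $U\setminus S$, which is no longer connected to the ring within $\{H'\ge j+1\}$. So these level lines are loops.

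We now apply Proposition~\ref{prop:loops}(1) to $H'$. Sum over $S$, $A$ and the chosen vertices, with $|S|=s$ and $|A|=k\le Cm^2$ fixed. Since $\rho\ge\log^2m$, the probability is at most
\[
e^{CsD^2}(Cm^2)^{s+3k}(Ck\zeta^{\rho/2})^k\le e^{CsD^2-c_*k\rho}.
\]
If $k\rho>D^3s$, this is at most $e^{-c_*D^3}$. There are only polynomially many choices of $B,j,\rho,s,k$.

For $U\subset\{H\le j\}$, use $H'=\max(H,\,j+1-\frac12\operatorname{dist}(\cdot,S))$ instead. The argument is the same, because a $*$-connected chain of faces cannot leave $B$ without meeting $\partial B$.
\end{proof}

\subsection{Detecting a path}
Let $\bar H_\ell(f)$ be the average of $H$ over the face $f$ and the $\ell-1$ faces directly above it. Call $f$ \emph{$\ell$-clean} if its distance from the paths is at least $2\ell$. Suppose that $\ell$ is a fixed positive power of $m$, with $\ell\le m^{1/4}$. Proposition~\ref{prop:loops}(2), with a large $p$, and a union bound show that w.h.p.
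\begin{equation}\label{eq:clean}
|\bar H_\ell(f)-\Hc(f)|\le\tfrac14\quad\text{for all $\ell$-clean $f\in\cW$}.
\end{equation}

\begin{lemma}\label{lem:detect}
Fix $0<\epsilon\le1/200$, and put $r=m^\epsilon$ and $\ell=r^{1/2}$. W.h.p., for every point $z\in\cW$ of a path there are faces $f,f'$ within distance $11r$ of $z$ such that
\[
u(f')-u(f)\ge7r,\qquad|t(f')-t(f)|\le3r,\qquad|\bar H_\ell(f')-\bar H_\ell(f)|\ge\tfrac12 .
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:cut} and~\eqref{eq:osc} with $D=r^{1/100}$. Take a maximal set of path edges within distance $25r$ of $z$ whose mutual distances are at least $3\ell$. These edges have at most $D+1$ different levels. For each level $i+\frac12$, apply Lemma~\ref{lem:cut} with $\rho=\ell$, with $B$ the square of radius $30r$ about $z$, and with $U=B\cap\{H\ge i+1\}$. This shows that the set has at most $CD^4r/\ell$ elements. Therefore at most $CD^4r\ell=o(r^2)$ faces within distance $20r$ of $z$ fail to be $\ell$-clean.

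It follows that there is a square $B'$ about $z$, of radius between $r$ and $2r$, whose boundary contains at most $CD^4\ell$ faces that are not $\ell$-clean. Let $j+\frac12$ be the level of the path through $z$. Let $U^+$ and $U^-$ be the components in $B'$ along its high and low sides at $z$. Lemma~\ref{lem:cut}, with one edge and $\rho=r/3$, gives
\[
|U^\pm\cap\partial B'|\ge\frac{r}{3D^3}>CD^4\ell .
\]
By~\eqref{eq:sides}, there are thus $\ell$-clean faces $f^\pm\in\partial B'$ with $\Hc(f^-)\le j<\Hc(f^+)$.

There is also an $\ell$-clean face $f'$ within distance $r$ of $z+(0,10r)$. Its corridor height differs from that of $f^+$ or from that of $f^-$. Now use~\eqref{eq:clean}.
\end{proof}

For $f,f'$ as in the lemma, $\bar H_\ell(f')-\bar H_\ell(f)$ is a probe of length $O(r)$ with $\|\phi\|_2^2=2/\ell$.

\begin{lemma}\label{lem:sparse}
Fix $0<\theta\le1/8$. W.h.p.\ there do not exist $200$ points of paths in $\cW$, within distance $m^{1/7}$ of each other, such that every two of them satisfy $|\Delta u|\ge m^\theta$ and $|\Delta t|\le|\Delta u|^{3/2}$.
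\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:detect} with $\epsilon=\min(\theta/2,1/200)$. Up to rounding, there are at most $Cm^2(m^{2/7})^{200}$ choices of the points. For each point, one of $O(r^4)$ probes has absolute value at least $\frac12$. Probes attached to different points satisfy $|\Delta u|\ge m^\theta/2$ and $|\Delta t|\le C|\Delta u|^{3/2}$. So $g\le e^{-c_*m^{\theta/2}}$ between them, and they are separated. By~\eqref{eq:fire}, the probability is at most
\[
Cm^2\big(m^{2/7}r^5m^{-1/3}\big)^{200}+o(1).
\]
This tends to zero, since $\frac27+\frac1{40}-\frac13<-\frac1{50}$.
\end{proof}

\subsection{Proofs of Propositions~\ref{prop:isolate},~\ref{prop:hit} and~\ref{prop:modulus}}

\begin{proof}[Proof of Proposition~\ref{prop:isolate}]
Consider the scales $\rho_i=100^im^\theta$ for $1\le i\le200$. Suppose that at each scale a path meets one of the two bands, and choose one such point for each scale. The points chosen for $i<i'$ satisfy $|\Delta u|\ge0.9\rho_{i'}$ and $|\Delta t|\le4\rho_{i'}^{1.1}$. All of them lie within distance $Cm^{1.1\theta}\le m^{1/7}$ of each other. Lemma~\ref{lem:sparse} excludes this. So (1) holds for some $\rho=\rho_i$.

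Let $B$ be the rectangle in (3), and let $\gamma$ be the maximal arc through $z$ in $B$. It avoids the bands, so both of its ends are on the vertical sides of $B$. It contains at least $c_*\rho^{0.1}$ edges that are at mutual distances at least $3\rho$ and at distance at least $2\rho$ from $\partial B$.

Let $U^+$ and $U^-$ be the components in $B$ along the high and low sides of $\gamma$. Lemma~\ref{lem:cut}, with $D=m^{\theta/100}$, gives
\[
|U^\pm\cap\partial B|\ge c_*\rho^{1.1}D^{-3}>30\rho .
\]
This exceeds the number of faces on the two vertical sides. So each of $U^\pm$ meets the top or the bottom of $B$. The corridor height is constant on each band. By~\eqref{eq:sides}, one of $U^\pm$ therefore meets the top and the other meets the bottom, and (2) follows.

Finally, $U^+$ and $U^-$ lie on opposite sides of $\gamma$ in $B$. So $\gamma$ separates the top of $B$ from the bottom, which gives (3).
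\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hit}]
Put $\ell=\lfloor m^{1/10}\rfloor$. Let $\mathcal G$ be the event that~\eqref{eq:clean} holds for this $\ell$ and that the conclusion of Proposition~\ref{prop:isolate} holds with $\theta=1/10$.

Suppose that $\mathcal G$ occurs and that a path crosses $I_i$ at $z$. Each of the two bands of $z$ contains an $\ell$-clean face in the column of $I_i$ with $u\in\frac12+\ell\Z$. These two faces $f,f'$ are within distance $C\ell$ of $z$ and have different corridor heights. So $|\bar H_\ell(f)-\bar H_\ell(f')|\ge\frac12$.

For each $i$ there are $O(L/\ell)$ possible pairs $f,f'$, and each pair gives a probe of length $O(\ell)$. Different segments are at vertical distance at least $c_*m^{1/9}$, which is much larger than $\ell$. Also $g(t,u)\le C(1+|t|)/|u|^3$. So probes belonging to different segments are separated. By~\eqref{eq:fire}, the probability in question is at most
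\[
C(L/\ell)^k\big(\bar w\,(\ell m^{-1/3})^k+m^{-100}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:modulus}]
For $i\ge0$ with $1000^i\le m^{2/3}$, put
\[
s_i=1000^i,\qquad y_i=10^im^{1/9},\qquad\delta_i=s_im^{-2/3}.
\]
Then $y_i^3=m^{1/3}s_i$ and $y_im^{-1/3}=\delta_i^{1/3}$. Let $V_i$ be the event that some arc of a path, contained in $\cW$, has width at most $s_i$ and height at least $y_i$. Lemma~\ref{lem:sparse} with $\theta=1/10$ gives $\Pp[V_0]\to0$.

On $V_{i+1}\setminus V_i$, some arc of width at most $1000s_i$ crosses nine consecutive horizontal slabs $\{qy_i\le u\le(q+1)y_i\}$, where $q\in\Z$. Inside each slab it has a subarc of height $y_i$. This subarc has width greater than $s_i$, so it meets a column with $t\in s_i\Z$.

Keeping every other slab, we obtain five segments of length $y_i$, each crossed by a path. Points on different segments satisfy $y_i\le|\Delta u|\le9y_i$ and $|\Delta t|\le1000s_i$. So Proposition~\ref{prop:hit} applies with $B=1001$.

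There are at most $C\delta_i^{-1}$ choices for the five columns. The sum of $\bar w$ over the choices of the slabs is at most $C\delta_i^{-1/3}$. Hence
\[
\Pp[\mathcal G\cap V_{i+1}\setminus V_i]\le C\delta_i^{-4/3}\delta_i^{5/3}+Cm^{-8}=C\delta_i^{1/3}+Cm^{-8}.
\]
Summing gives $\Pp[V_i]\le C\delta_i^{1/3}+o(1)$, uniformly in $i$. Finally, choose $i$ with $\delta\le\delta_i<1000\delta$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:KW}}\label{app:KW}

We follow~\cite{KLM13,Lis14}. Consider a finite graph drawn in the plane with polygonal edges, which may cross transversally, and give it edge weights $\mathsf x_e$. For directed edges $e,e'$ such that $e'$ follows $e$ without reversing it, set
\[
\Lambda(e,e')=\mathsf x_ee^{\mathrm i\angle(e,e')/2}.
\]
Here $\angle(e,e')$ is the total turning from the start of $e$ to the start of $e'$. All other entries of $\Lambda$ are zero. The Kac--Ward formula with crossings~\cite{KLM13} states that
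\begin{equation}\label{eq:KW}
\det(I-\Lambda)=\Big(\sum_{\eta}(-1)^{\mathrm{cr}(\eta)}\prod_{e\in\eta}\mathsf x_e\Big)^2 .
\end{equation}
The sum is over even subgraphs, and $\mathrm{cr}(\eta)$ is the number of crossings in $\eta$.

Draw our graph without crossings. Draw an additional edge $e_0$ from $x$ to $y$, which may cross the others. Give $e_0$ the weight $s$. Give every other edge the weight $\pm\tanh J$, with the minus sign if it crosses $e_0$ an odd number of times. Let $\Lambda$ be the matrix of the graph without $e_0$.

The matrix $\Lambda$ has one block for each vertex, from incoming to outgoing edges. Consider a vertex of degree $k$, with outgoing directions $\varphi_1<\dots<\varphi_k$ in $[0,2\pi)$. The turn from the $i$th edge to the $l$th is $\varphi_l-\varphi_i-\pi\operatorname{sgn}(l-i)$. Up to diagonal unitary factors, the block is therefore $\tanh J$ times the matrix $(\operatorname{sgn}(l-i))_{i,l\le k}$. For $k\le4$ this matrix has norm at most $1+\sqrt2$. Hence $\|\Lambda\|\le\zeta<1$.

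Let $Z=\sum_\eta(\tanh J)^{|\eta|}$, summed over the even subgraphs without $e_0$. Let $Z^-$ be the same sum with the signed weights. Then $|Z^-|\le Z$, and $Z^-\ne0$ by~\eqref{eq:KW}. For subgraphs containing $e_0$, the signs of the weights cancel the crossing sign. By the high-temperature expansion, the right side of~\eqref{eq:KW} for the graph with $e_0$ is thus
\[
\big(Z^-+sZ\langle\tau_x\tau_y\rangle\big)^2.
\]

By a Schur complement, the left side is $(Z^-)^2(1-s\Theta+O(s^2))$, where $\Theta$ is a sum of at most $32$ terms. Each term has modulus $\tanh J\,|(I-\Lambda)^{-1}(e,e')|$, where $e$ starts at one of $x,y$ and $e'$ ends at the other. For such edges $\Lambda^r(e,e')=0$ when $r<d-1$. So $|\Theta|\le32\zeta^d/(1-\zeta)$. Comparing the coefficients of $s$ gives
\[
Z\langle\tau_x\tau_y\rangle=\tfrac12|Z^-||\Theta|\le\frac{16\,Z\zeta^d}{1-\zeta}.\qed
\]

\section{Proof of Lemma~\ref{lem:kernel}}\label{app:kernel}

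\subsection*{The smooth term}
Let $b\ge1$ and $b'$ be the larger and the smaller of $|t(x)-t(y)|$ and $|u(x)-u(y)|$. By~\cite[Lemma 4.7]{CJ16}, as restated in~\cite[Appendix A]{BCJ22},
\[
|\mathbb K^{-1}(x,y)|\le Cb^{-1/2}\cC^{2b}\big(e^{-c_*b'^2/b}+e^{-c_*b}\big).
\]
This gives the first bound directly when $b=|\Delta t|$. When $b=|\Delta u|$, it suffices to note that $\cC^{2(b-b')}e^{-c_*b'^2/b}$ decays exponentially in $b$, uniformly in $0\le b'\le b$.

\subsection*{The third quadrant}
Put
\[
\mathsf G(\omega)=\frac{\omega-\sqrt{\omega^2+2c}}{\sqrt{2c}},\qquad
\Phi_{z_1,z_2}(\omega)=\frac{\omega^{2m}\,\mathsf G(\omega)^{2m-z_1/2}}{\mathsf G(1/\omega)^{2m-z_2/2}}.
\]
The square root has its cut on $\mathrm i[-\sqrt{2c},\sqrt{2c}]$ and is chosen so that $|\mathsf G|<1$ off the cut. Suppose that all coordinates of $x$ and $y$ lie in $(0,n)$. By~\cite[Theorem 2.3 and Corollary 2.4]{CJ16}, $\mathbb K_{\mathrm A}(x,y)$ is a sum of four terms. Up to a unimodular factor, each term equals
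\begin{equation}\label{eq:B}
\frac1{(2\pi\mathrm i)^2}\int_{|\omega_1|=p}\frac{d\omega_1}{\omega_1}\int_{|\omega_2|=1/p}\frac{\omega_2\,d\omega_2}{\omega_2^2-\omega_1^2}\,
\frac{\Phi_{x_1+1,x_2'}(\omega_1)}{\Phi_{y_1',y_2+1}(\omega_2)}\,Q(\omega_1,\omega_2).
\end{equation}
Here $\sqrt{2c}<p<1$, $x_2'\in\{x_2,2n-x_2\}$ and $y_1'\in\{y_1,2n-y_1\}$. The function $Q$ belongs to a finite set that does not depend on $m$. It is analytic when both variables lie in the annulus $\sqrt{2c}<|\omega|<1/\sqrt{2c}$. The shifts by $1$ in the indices change $\Phi$ only by bounded factors, and we ignore them.

Write $\omega=e^{s+\mathrm i\vartheta}$. For a point with coordinates $(t,u)$,
\[
\log|\Phi|=2ms+(2m-u)\log\Big|\frac{\mathsf G(\omega)}{\mathsf G(1/\omega)}\Big|-t\log|\mathsf G(\omega)\mathsf G(1/\omega)|.
\]
The first logarithm on the right is odd in $s$. Since $\omega\mathsf G'/\mathsf G=-(1+2c\omega^{-2})^{-1/2}$, it equals $-sF(\vartheta)+O(|s|^3)$, where
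\[
F(\vartheta)=2\operatorname{Re}(1+2ce^{2\mathrm i\vartheta})^{-1/2}.
\]
The identity $|1+2ce^{2\mathrm i\vartheta}|^2=(1-2c)^2+8c\cos^2\vartheta$ gives
\[
c_*\le F(\vartheta)\le\frac{1-c_*\cos^2\vartheta}{|\xi|}.
\]
Since $2m-u=2m|\xi|-(u-u_c)$, it follows that in $\cW$
\[
2m-(2m-u)F(\vartheta)\ge c_*m\cos^2\vartheta+c_*(u-u_c)_+-Cm^{1/3}.
\]
The second logarithm is even in $s$ and symmetric about $\vartheta=\pm\pi/2$. As $|\mathsf G(\pm\mathrm i)|=\cC$, it equals $2\log\cC+O(s^2+\cos^2\vartheta)$.

Take $p=e^{-Am^{-1/3}}$. Recall that $|t|\le Tm^{2/3}$. If the constant $A$ is large enough in terms of $a$ and $T$, the estimates above give
\begin{equation}\label{eq:Phi}
\begin{split}
|\Phi_{x_1,x_2}(\omega_1)|&\le C\,\cC^{-2t(x)}w(x)\,e^{-m^{2/3}\cos^2\vartheta_1},\\
|\Phi_{y_1,y_2}(\omega_2)|^{-1}&\le C\,\cC^{2t(y)}\,e^{-m^{2/3}\cos^2\vartheta_2}.
\end{split}
\end{equation}

For the reflected indices we have
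\[
\Phi_{x_1,2n-x_2}(\omega_1)=\omega_1^{2m}\,\mathsf G(\omega_1)^{2m-x_1/2}\,\mathsf G(1/\omega_1)^{2m-x_2/2}.
\]
This has modulus at most $p^{2m}=e^{-2Am^{2/3}}$. The same bound holds for $1/\Phi_{2n-y_1,y_2}(\omega_2)$. For large $A$, these factors therefore satisfy~\eqref{eq:Phi} as well.

On the contours $|\omega_2^2-\omega_1^2|\ge c_*m^{-1/3}$, and each angular integral contributes at most $Cm^{-1/3}$. So~\eqref{eq:B} is at most $Cm^{-1/3}\cC^{2t(y)-2t(x)}w(x)$ in modulus, as required.

\subsection*{Near the center}
In the remaining case, both $x$ and $y$ are within distance $O(m^{2/3})$ of the center. Here we use~\cite[Theorem 2.3]{CJ16} directly, since it holds for all $x$ and $y$. It writes $\mathbb K_{\mathrm A}(x,y)$ as a sum of four integrals over a torus $|v_1|=|v_2|=1$. Each integrand is a bounded function times one factor for each variable $v$, of modulus
\[
(2c)^{-m}\,|r|^q\big(1+\sqrt{1-r^2}\big)^{2m-q},\qquad r=c(v+v^{-1})\in[-2c,2c].
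\]
Here $2q$ is one of $x_2$, $2n-x_2$, $y_1$ and $2n-y_1$. Since $q=2m+O(m^{2/3})$, each factor is at most $(2c)^me^{Cm^{2/3}}$. As $2c<1$, this is far smaller than the required bound, which is at least $e^{-Cm^{2/3}}$. \qed

\end{document}
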